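\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\ES}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ran}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cost}{\operatorname{Cost}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\ }

\title[The critical bias on Cayley graphs]{A sharp transition for the speed of biased walk on supercritical percolation clusters of every Cayley graph}
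\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a Cayley graph of a finitely generated group, and let a constant field on $G$ be given by a non-zero homomorphism from the group to $\R$. For every $p\in(p_c,1)$, we prove that the random walk driven by this field on an infinite percolation cluster has a critical bias in $(0,\infty)$: the speed is positive below it and zero above it. The critical bias is half the exponential decay rate of the depth of a trap, and the same rate governs the displacement in the zero-speed phase. This was previously known for $\Z^d$. We assume nothing about growth, amenability or the number of infinite clusters.

The proof uses no renormalization. Its main step is to deduce from an entropy production inequality that the number of sites visited is at most of the order of the distance travelled along the field. We also prove that half-spaces of $G$ percolate for every $p>p_c$.
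\end{abstract}

\maketitle

\section{Introduction}

A particle that is pushed through a disordered medium can be slowed down by pushing it harder. The field drives it into dead ends, from which it can escape only by moving against the field. Barma and Dhar \cite{BD} predicted that, on a supercritical percolation cluster, this effect reduces the velocity to zero at a finite field strength. Their model has become a standard test case for the theory of trapping, which is surveyed in \cite{BF}.

The first rigorous transition of this kind was found by Lyons, Pemantle and Peres \cite{LPP}, for a walk biased away from the root of a Galton--Watson tree. On $\Z^d$, Berger, Gantert and Peres \cite{BGP} (for $d=2$) and Sznitman \cite{Sznitman} showed that the speed is positive in a weak field and zero in a strong one. Fribergh and Hammond \cite{FH} proved that a single critical value separates the two behaviors, and expressed it through the tail of the depth of a trap. Later work on $\Z^d$ has treated anomalous fluctuations \cite{BC} and the fine asymptotics of the long finite clusters that traps resemble \cite{FH2,FH3,AK}.

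The explanation of the transition makes no reference to Euclidean space, but its proof does. The argument of \cite{FH} relies on block renormalization, on the topology of surfaces in $\Z^d$ and on the polynomial volume of boxes. None of these is available in the general setting for percolation proposed by Benjamini and Schramm \cite{BS}. In that setting, even the rarity of large finite clusters was established only recently: for nonamenable graphs in \cite{HH}, for graphs of polynomial growth in \cite{CMT}, and for all transitive graphs by Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}.

In this article we prove that the sharp transition occurs on every Cayley graph, for every constant field, throughout the supercritical phase. The method is different from that of \cite{FH}. Given \cite{DERST}, it also provides a short new proof on $\Z^d$.

\subsection{The model}

Let $\Gamma$ be a group with identity $o$, generated by a finite symmetric set $S\not\ni o$. Its Cayley graph $G$ has edges $\{x,xs\}$ for $x\in\Gamma$ and $s\in S$, and $\Gamma$ acts on $G$ by left translation. We write $|x|$ for the distance from $o$ to $x$.

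Under $P_p$, each edge $e$ is independently open ($\omega(e)=1$) with probability $p$, and closed ($\omega(e)=0$) otherwise. We always suppose that $p_c<p<1$, where $p_c$ is the critical probability of $G$. Let $K(x)$ be the open cluster of $x$, let $\I_x=\{|K(x)|=\infty\}$, and put $\I=\I_o$.

A constant field is a potential whose increments are translation invariant. Thus we fix a non-zero homomorphism $h:\Gamma\to\R$, normalized so that $\max_{s\in S}h(s)=1$, and call $h(x)$ the \emph{height} of $x$. For a bias $\lambda>0$ and neighbors $x,y$, put
\[
c^\omega(x,y)=\omega(\{x,y\})\,e^{\lambda(h(x)+h(y))},\qquad \pi^\omega(x)=\sum_{s\in S}c^\omega(x,xs).
\]
Under $P^\omega_x$, the walk $(X_n)$ starts at $x$ and has transition probabilities $p^\omega(x,y)=c^\omega(x,y)/\pi^\omega(x)$. It stays put at an isolated vertex. The annealed law is $\PR=P_p\times P^\omega_o$; we do not condition it on $\I$.

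Besides $\Z^d$ with an arbitrary generating set, the examples include the Heisenberg group, lamplighter groups over $\Z$, Baumslag--Solitar groups, free groups, surface groups, and $\Gamma'\times\Z$ for any infinite finitely generated group $\Gamma'$.

\subsection{Results}

Let $K_n(x)$ be the open cluster of $x$ in the half-space $\{h\ge h(x)-n\}$. If $K(x)$ is infinite and $K_n(x)$ is finite, then $x$ lies in a trap: in order to escape, the walk must descend by more than $n$. Set
\[
q_n=P_p\big[\I,\ |K_n(o)|<\infty\big].
\]

\begin{proposition}\label{p:q}
There are $C>c>0$ such that $e^{-Cn}\le q_n\le Ce^{-cn}$ for all $n\ge1$.
\end{proposition}

We may therefore define three numbers in $(0,\infty)$:
\[
\zeta=\liminf_{n\to\infty}\frac{-\log q_n}{n},\qquad \lambda_c=\frac\zeta2,\qquad \gamma=\frac{\zeta}{2\lambda}.
\]
Our main theorem is the following.

\begin{theorem}\label{t:main}
Let $G$ be any Cayley graph, let $h$ be as above, and let $p\in(p_c,1)$. For each $\lambda>0$ there are constants $\bar v\ge v\ge0$ such that, $\PR$-almost surely on $\I$,
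\[
h(X_n)\to\infty,\qquad \frac{h(X_n)}n\to v,\qquad \frac{|X_n|}n\to\bar v .
\]
Moreover,
\begin{enumerate}
\item if $\lambda<\lambda_c$, then $v>0$;
\item if $\lambda>\lambda_c$, then $v=\bar v=0$.
\end{enumerate}
\end{theorem}

The second theorem describes the displacement at and above the critical bias.

\begin{theorem}\label{t:exp}
If $\gamma\le1$, then, $\PR$-almost surely on $\I$,
\[
\liminf_{n\to\infty}\frac{\log h(X_n)}{\log n}=\gamma .
\]
If $n^{-1}\log q_n$ converges, then this lower limit is a limit.
\end{theorem}

\begin{remark}
On $\Z^d$, the ratio $q_n/P_p[\I]$ is the tail of the backtrack function of \cite{FH}, and $n^{-1}\log q_n$ is shown there to converge. In this case the two theorems give the critical bias and the displacement exponent found in \cite{FH}.
\end{remark}

Proposition~\ref{p:q} implies that supercritical percolation survives in a half-space. On $\Z^d$ this is a form of the Grimmett--Marstrand theorem \cite{GM}, and we know of no proof in the literature for general groups. We derive it from a stronger statement. Let $\psi(x)=\psi_0(x^{-1}\omega)$, with $\psi_0$ a bounded measurable function of the configuration, and put
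\[
\Cost(\psi)=\sum_{s\in S}E_p\Big[\omega(\{o,s\})\,\big|h(s)+\psi(s)-\psi(o)\big|\Big],\qquad \nu=\inf_\psi\Cost(\psi).
\]
The level sets of $h+\psi$ are surfaces that cut across the field, and $\Cost(\psi)$ measures the density of the open edges that cross them. So $\nu$ is an analogue of the flow constant of a random network \cite{CC}.

\begin{theorem}\label{t:flux}
For every $p\in(p_c,1)$ we have $\nu>0$. Moreover, $o$ is joined to infinity in $\{h\ge0\}$ with positive probability. In particular, the half-space $\{h\ge0\}$ has the same critical probability as $G$.
\end{theorem}

\subsection{The geometry of traps}\label{s:greedy}

We study traps through one exploration of the cluster, a relative of invasion percolation \cite{CCN} that always moves as high as it can.

Put $x_0=o$. Once $A=\{x_0,\dots,x_{i-1}\}$ has been found, examine the hitherto unexamined edges from $A$ to $\Gamma\setminus A$ in decreasing order of the height of their outer endpoint, breaking ties by a fixed enumeration. Call the first open one $e_i$, and its outer endpoint $x_i$. If none is open, then $A=K(o)$ and the exploration stops. The edges $e_i$ form a tree, which is infinite exactly on $\I$. Any event that mentions $x_i$ is understood to require that $x_i$ exists.

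The exploration lists all of $K_n(o)$ before it goes below height $-n$. Hence it goes below $-n$ if and only if $K_n(o)$ is finite and some open edge leaves $K_n(o)$.

\begin{proposition}\label{p:greedy}
There are $C>c>0$ such that, for all $n,i\ge1$,
\begin{align}
P_p\big[h(x_j)<-n\text{ for some }j\big]&\le Cq_n,\label{e:dip}\\
P_p\big[h(x_i)\le i^{1/4}\big]&\le C\exp(-c\,i^{1/4}).\label{e:rise}
\end{align}
Furthermore, $E_p[|K(o)|;\I^c]<\infty$.
\end{proposition}

It follows that a trap of depth $n$ typically has a number of vertices that is polynomial in $n$, even when the ball of radius $n$ has exponentially many. Finding the way out also takes only polynomially many steps.

\subsection{Heuristics for the critical bias}

The value of $\lambda_c$ has the same explanation as on $\Z^d$. The measure $\pi^\omega$ is larger at the tip of a trap of depth $n$ than at its entrance by a factor of order $e^{2\lambda n}$, so a visit to the tip delays the walk for about this long. Such traps have frequency about $e^{-\zeta n}$. The mean delay should therefore be finite when $2\lambda<\zeta$ and infinite when $2\lambda>\zeta$.

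Here is the rigorous form of this computation. Let $\Ran_n=|\{X_0,\dots,X_n\}|$ be the range of the walk. For $\epsilon\in(0,1/2]$, let $N$ be an independent time with $\PR[N\ge n]=(1-\epsilon)^n$ for $n\ge0$.

\begin{proposition}\label{p:time}
Let $0<\beta\le1$ and $\beta<\gamma$. There is $c>0$ such that $\ES[\Ran_N]\ge c\,\epsilon^{-\beta}$ for all $\epsilon\in(0,1/2]$.
\end{proposition}

This says that the walk finds new sites at the predicted rate. It does not say that these sites lie in the direction of the field, and on a general group there are two obstacles to showing that they do.
\begin{enumerate}
\item A ball of radius $n$ may contain traps whose depth is of order $n$. A union bound over the places where the walk might be trapped is then useless.
\item On $\Z^d$, progress along the field is obtained from a spectral gap and a pointwise bound on transition probabilities, summed over the possible positions of the walk. Under exponential growth, the number of positions outweighs the gap.
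\end{enumerate}

\subsection{Entropy production}

The next theorem takes the place of the dynamic renormalization of \cite{FH}. It holds for every bias.

\begin{theorem}\label{t:range}
For every $\lambda>0$ there is $C$ such that, for all $\epsilon\in(0,1/2]$,
\[
\ES[\Ran_N]\le C\Big(1+\ES\big[\max_{n\le N}h(X_n)\big]\Big).
\]
\end{theorem}

The proof starts a walker at every vertex and studies the total occupation density. This density is stationary, so volume growth plays no role. The work done by the field bounds the entropy production, which measures how far the density is from a multiple of $\pi^\omega$. If the walkers made little progress, their density would therefore grow like $e^{2\lambda h}$ along the greedy exploration. But the rate at which walkers first arrive next to a set does not depend on the configuration inside it, and the explored set is only of polynomial size. These two facts are incompatible.

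The relation between work and entropy production is classical \cite{LS}, and entropy bounds have been used for driven tagged particles, for example in \cite{Lo}. The new point is to combine it with the independence of first arrivals.

\subsection{Scope of the method and open problems}

We do not decide whether $v=0$ at $\lambda=\lambda_c$. We control moments of the regeneration time only up to order one, so we do not extend the central limit theorem that \cite{FH} proves for $\gamma>2$. We do not know whether $n^{-1}\log q_n$ converges on every Cayley graph. The questions raised in \cite{FH} about unimodality of $v$ in $\lambda$ and monotonicity of $\lambda_c$ in $p$ make sense on any group, and are not addressed here.

\subsection{Plan of the paper}

Section~\ref{s:not} fixes notation. Section~\ref{s:lower} shows that traps slow the walk as predicted. Section~\ref{s:regen} constructs regeneration times and estimates their moments, and Section~\ref{s:proofs} deduces Theorems~\ref{t:main} and~\ref{t:exp}. Proposition~\ref{p:time} is proved in Section~\ref{s:time} and Theorem~\ref{t:range} in Section~\ref{s:range}.

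The percolation results, namely Theorem~\ref{t:flux} and Propositions~\ref{p:q} and~\ref{p:greedy}, are proved in Section~\ref{s:perco}, independently of the other sections. Apart from textbook material, we quote only the results of \cite{DERST} and \cite{BLS} stated at the start of that section.

\section{Notation}\label{s:not}

Constants $c,C\in(0,\infty)$ may depend on $G,h,p,\lambda$ and may change from line to line. We fix $t\in S$ with $h(t)=1$. An edge \emph{touches} a set of vertices if it has an endpoint in that set. We write $T_A=\inf\{n\ge0:X_n\in A\}$, $T_x=T_{\{x\}}$, and
\[
\Delta_a=\inf\{n:h(X_n)>a\},\qquad D=\inf\{n:h(X_n)<0\}.
\]

A random function on $\Gamma$ or $\Gamma^2$ is \emph{stationary} if it is unchanged when its arguments and the underlying randomness are translated by the same element. If the randomness has a translation invariant law, then the \emph{mass transport principle} \cite[Chapter 8]{LP} states that
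\[
\sum_xE[H(o,x)]=\sum_xE[H(x,o)]
\]
for every stationary $H$ that is non-negative, or for which the sums converge absolutely.

Every non-zero transition probability is at least $\kappa=e^{-2\lambda}/|S|$. At a non-isolated vertex,
\begin{equation}\label{e:pi}
e^{-\lambda}\le e^{-2\lambda h(x)}\pi^\omega(x)\le|S|e^{\lambda}.
\end{equation}
Let $\Res(x)$ be the effective resistance from $x$ to infinity. Then $g(x)=\pi^\omega(x)\Res(x)$ is the expected number of visits to $x$ under $P^\omega_x$. We refer to \cite[Chapter 2]{LP} for electrical networks.

Let $\F_n$ be generated by $X_0,\dots,X_n$ and the states of the edges touching $\{X_0,\dots,X_{n-1}\}$. Given $\F_n$, all other edges are independently open with probability $p$.

A vertex $y$ is a \emph{gate} if the open edges at $y$ are exactly those to $yt^{-1}$ and $yt$. Let $\PR^*$ be $\PR$ conditioned on $t^{-1}$ being a gate. A time $n\ge2$ is a \emph{ladder time} if
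\begin{enumerate}
\item $h(X_j)\le h(X_{n-2})$ for all $j\le n-2$;
\item $X_{n-1}=X_{n-2}t$ is a gate, and $X_n=X_{n-1}t$.
\end{enumerate}

\begin{lemma}\label{l:fresh}
\begin{enumerate}
\item[(i)] Let $a\ge0$. On $\{\Delta_a<\infty\}$, the conditional probability given $\F_{\Delta_a}$ that $\Delta_a+2$ is a ladder time is at least $c$.
\item[(ii)] Given $\F_n$, on the event that $n$ is a ladder time, the walk $(X_n^{-1}X_{n+j})_{j\ge0}$ stopped on reaching a negative height has the $\PR^*$-law of $(X_{j\wedge D})_{j\ge0}$. This holds jointly with the states of the edges touching the vertices visited before stopping.
\item[(iii)] Let $m\le\infty$, and let $A$ be an event of $(X_j)_{j\le m}$ on which $h(X_j)>0$ for $1\le j\le m$. Then $\PR^*[A]\ge\kappa\PR[A]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $y=X_{\Delta_a}$. The edges at $yt$ lie in $\{h\ge h(y)\}$, so they have not been revealed. Thus $yt$ is a gate, and the walk next steps to $yt$ and $yt^2$, with probability at least $p^2(1-p)^{|S|-2}\kappa^2$.

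(ii) The only revealed edges that can touch $\{h\ge h(X_n)\}$ are those at the gate $X_{n-1}$.

(iii) Modify $\omega$ so as to make $t^{-1}$ a gate. No vertex of positive height is adjacent to $t^{-1}$. Hence, for a path in $A$, only the probability of the first step can change, and if it was positive it is still at least $\kappa$.
\end{proof}

\section{Slowdown caused by traps}\label{s:lower}

\begin{proposition}\label{p:slow}
Put $m_L=\lfloor L^{-9}e^{2\lambda L}\rfloor$. Almost surely, for all large integers $L$,
\[
\max_{n\le m_L}h(X_n)\le L^{26}/q_L .
\]
\end{proposition}

\begin{proof}
Throughout the proof, $L$ is large.

\step{Step 1: Most traps are small.}
Call $x$ a \emph{tip} if $|K_L(x)|\le L^8$ and some open edge leaves $K_L(x)$. On $\I\cap\{|K_L(o)|=i\}$ we have $h(x_i)<-L$. By \eqref{e:rise} and Proposition~\ref{p:q},
\[
P_p[o\text{ is a tip}]\ge q_L-Ce^{-cL^2}\ge q_L/2 .
\]

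\step{Step 2: Leaving and entering a trap.}
Let $x$ be a tip, and put $K=K_L(x)$ and $w=e^{2\lambda(h(x)-L)}$. Open edges inside $K$ have conductance at least $w$. An open edge leaving $K$ ends at a height in $[h(x)-L-1,h(x)-L)$, so its conductance lies between $cw$ and $Cw$.

Let $\alpha$ be the probability that the walk from $x$ leaves $K$ before returning to $x$. Then $\pi^\omega(x)\alpha$ is the effective conductance from $x$ to $\Gamma\setminus K$. Keeping a single path, or shorting all of $K$, we find that
\[
cwL^{-8}\le\pi^\omega(x)\alpha\le CwL^8 .
\]
The upper bound gives $\alpha m_L\le1/2$. So the walk from $x$ remains in $K$ for $m_L$ steps with probability at least $1/2$. By reversing paths,
\[
\sum_{y\notin K}\pi^\omega(y)P^\omega_y\big[T_x<\infty,\ X_1,\dots,X_{T_x}\in K\big]=\pi^\omega(x)\alpha .
\]
Every $y$ that contributes has $\pi^\omega(y)\le Cw$. Hence the probabilities in this sum add up to at least $cL^{-8}$.

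\step{Step 3: Moving the entrance to the origin.}
For the walk started at $y$, let $A(y,x)$ be the following event: $x$ is a tip, $y\notin K_L(x)$, and from time $1$ the walk stays in $K_L(x)$ both until it has visited $x$ and until time $m_L$. Steps 1 and 2 and mass transport give
\[
\sum_x\PR[A(o,x)]\ge cL^{-8}q_L .
\]
Consider all $x$ for which $A(o,x)$ occurs. The sets $K_L(x)$ are the clusters of $X_1$ in nested half-spaces, so the largest of them contains all these $x$. There are thus at most $L^8$ such $x$.

On $A(o,x)$, an open edge joins $o\notin K_L(x)$ to $K_L(x)$, so $o$ is lower than every vertex of $K_L(x)$. With Lemma~\ref{l:fresh}(iii), we obtain
\begin{equation}\label{e:stuck}
\PR^*\big[0<h(X_j)\le L^8\text{ for }1\le j\le m_L\big]\ge cL^{-16}q_L .
\end{equation}

\step{Step 4: Repeated trials.}
Let $a_i=i(L^8+3)$. Given $\F_{\Delta_{a_i}}$, on $\{\Delta_{a_i}<\infty\}$, Lemma~\ref{l:fresh} and \eqref{e:stuck} show that $\Delta_{a_{i+1}}>m_L$ with probability at least $cL^{-16}q_L$. Therefore
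\[
\PR[\Delta_{a_i}\le m_L]\le(1-cL^{-16}q_L)^i .
\]
Take $i=\lceil L^{17}/q_L\rceil$ and apply the Borel--Cantelli lemma.
\end{proof}

\section{Moments of the regeneration time}\label{s:regen}

\subsection{The regeneration structure}

We adapt the construction of \cite{SZ,Sznitman}. A ladder time $n$ is a \emph{regeneration time} if $h(X_j)\ge h(X_n)$ for all $j\ge n$. Let $\tau_1$ be the first regeneration time, and let $\tau_{k+1}$ be the first one that is at least $\tau_k+2$. The $k$-th \emph{block} is the path
\[
\big(X_{\tau_k}^{-1}X_{\tau_k+j}\big)_{0\le j\le\tau_{k+1}-\tau_k}.
\]

\subsection{Main properties}

\begin{lemma}\label{l:noback}
We have $\PR^*[D=\infty]>0$.
\end{lemma}

We may thus set $\hat\PR=\PR^*[\,\cdot\mid D=\infty]$, with expectation $\hat\ES$.

\begin{lemma}\label{l:renew}
Almost surely on $\I$, all the $\tau_k$ are finite. Given $\tau_1<\infty$, the blocks and the path up to time $\tau_1$ are independent, and each block has the $\hat\PR$-law of $(X_j)_{j\le\tau_1}$.
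\end{lemma}

\begin{theorem}\label{t:moments}
For every $\lambda>0$ we have $\hat\ES[\Ran_{\tau_1-1}]<\infty$. If $0<\beta\le1$ and $\beta<\gamma$, then $\hat\ES[\tau_1^\beta]<\infty$.
\end{theorem}

\subsection{Proofs}

\begin{proof}[Proof of Lemma~\ref{l:noback}]
Fix an integer $L\ge2$. For $a\in\R$, let $f_a(x)$ be the probability that the walk from $x$ visits $\{h\ge a+L\}$, and does so before visiting $\{h\le a\}$. The function
\[
\psi(x)=\int_\R\big(f_a(x)-\one\{a<h(x)\}\big)\,da
\]
is stationary, with values in $[-L,0]$. For $s\in S$,
\[
h(s)+\psi(s)-\psi(o)=\int_{-\infty}^1\big(f_a(s)-f_a(o)\big)\,da .
\]
By Theorem~\ref{t:flux} and the Cauchy--Schwarz inequality, $0<\nu^2\le C\mathcal E$, where $C$ does not depend on $L$ and
\[
\mathcal E=\sum_{s\in S}E_p\int_\R e^{-2\lambda a}c^\omega(o,s)\big(f_a(s)-f_a(o)\big)^2\,da .
\]

For neighbors $x,y$, put
\[
H(x,y)=\int_\R e^{-2\lambda a}c^\omega(x,y)\big(f_a(y)-f_a(x)\big)\big(1-f_a(x)\big)\,da .
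\]
This function is bounded and stationary, and $\mathcal E=\sum_sE_p[H(o,s)+H(s,o)]$. By mass transport, $\mathcal E=2E_p\sum_sH(o,s)$.

Consider the integrand of $\sum_sH(o,s)$. It vanishes for $a\le-L$, because $f_a(o)=1$. It vanishes for $-L<a<0$, because $f_a$ is harmonic at $o$. It vanishes for $a\ge1$, because $f_a$ is zero at $o$ and its neighbors. For $0\le a<1$, it is at most
\[
\pi^\omega(o)\,P^\omega_o[h(X_j)>0\text{ for }1\le j\le L].
\]
Hence $\PR[h(X_j)>0\text{ for }1\le j\le L]\ge c$, uniformly in $L$. Let $L\to\infty$ and use Lemma~\ref{l:fresh}(iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:renew}]
\step{Step 1: The height is unbounded above on $\I$.}
By \eqref{e:rise}, almost surely on $\I$ we have $h(x_i)>i^{1/4}$ for all large $i$. The resistances of the edges $e_i$ are then summable, so the walk is transient.

If $h(x)\le-a<0$, reversibility gives $P^\omega_o[X_n=x]\le Ce^{-2\lambda a}P^\omega_x[X_n=o]$. Summing over $x$ and using mass transport, we find that $\PR[h(X_n)\le-a]\le Ce^{-2\lambda a}$. Hence $\limsup h(X_n)>-\infty$ almost surely.

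Now fix a rational $a$, and suppose that the walk is transient with $\limsup h(X_n)\in(a,a+1)$. It then visits infinitely many distinct vertices $x$ with $h(x)>a$, and for all but finitely many of them it never visits $xt$. At the first visit to $x$, if $xt$ has not yet been visited, the edge $\{x,xt\}$ is unrevealed. The next step then goes to $xt$ with conditional probability at least $p\kappa$. By the conditional Borel--Cantelli lemma, $h(X_n)>a+1$ infinitely often, which is a contradiction. So $\sup_nh(X_n)=\infty$ almost surely on $\I$.

\step{Step 2: Renewal.}
By Lemmas~\ref{l:fresh} and~\ref{l:noback}, on $\{\Delta_a<\infty\}$,
\begin{equation}\label{e:chance}
\PR\big[\Delta_a+2\text{ is a regeneration time}\mid\F_{\Delta_a}\big]\ge c .
\end{equation}
L\'evy's zero--one law and Step 1 show that $\tau_1<\infty$ almost surely on $\I$. This also holds under $\hat\PR$, because $\hat\PR\ll\PR$ and $\hat\PR[\I]=1$. (In a finite cluster, the walk would visit $t^{-1}$.)

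The event $\{\tau_1=n\}$ is the intersection of $\{h(X_j)\ge h(X_n)\text{ for all }j\ge n\}$ with the following event in $\F_n$: the time $n$ is a ladder time, and for each earlier ladder time $m$ the walk has gone below $h(X_m)$ during $[m,n]$. By Lemma~\ref{l:fresh}(ii), given $\tau_1<\infty$, the translated walk after $\tau_1$ is independent of the past and has law $\hat\PR$, jointly with the edges at the vertices it visits. Its first regeneration time is $\tau_2-\tau_1$. The lemma follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:moments}]
Put $z=\hat\ES[(1-\epsilon)^{\tau_1}]$, and let $J$ be the number of $k\ge1$ with $\tau_k\le N$. By Lemma~\ref{l:renew}, $\ES[J]\le1/(1-z)$.

The finite times $\Delta_a$ with $a=0,1,2,\dots$ are distinct, and every regeneration time is of the form $\tau_k$ or $\tau_k+1$. By \eqref{e:chance},
\[
\ES\big[\max_{n\le N}h(X_n)\big]\le\sum_{a\ge0}\PR[\Delta_a\le N]\le C\,\ES[J].
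\]
Theorem~\ref{t:range} now gives
\begin{equation}\label{e:upper}
\ES[\Ran_N]\le\frac C{1-z}.
\end{equation}

The sets $\{X_j:\tau_k\le j<\tau_{k+1}\}$ occupy disjoint ranges of heights. Counting those that are completed by time $N$ yields
\[
\ES[\Ran_N]\ge\ES\big[(1-\epsilon)^{\tau_1};\tau_1<\infty\big]\,
\frac{\hat\ES\big[\Ran_{\tau_1-1}(1-\epsilon)^{\tau_1}\big]}{1-z}.
\]
Compare this with \eqref{e:upper} and let $\epsilon\downarrow0$ to obtain the first assertion.

Proposition~\ref{p:time} and \eqref{e:upper} give $\hat\ES[1-(1-\epsilon)^{\tau_1}]\le C\epsilon^\beta$. For $\beta=1$, dividing by $\epsilon$ and letting $\epsilon\downarrow0$ shows that $\hat\ES[\tau_1]<\infty$. For $\beta<1$, apply the bound with some $\beta'\in(\beta,\min(1,\gamma))$. It gives $\hat\PR[\tau_1\ge1/\epsilon]\le C\epsilon^{\beta'}$, so $\hat\ES[\tau_1^\beta]<\infty$.
\end{proof}

\section{Proofs of the two theorems on displacement}\label{s:proofs}

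We work on $\I$, and define $k(n)$ for $n\ge\tau_1$ by $\tau_{k(n)}\le n<\tau_{k(n)+1}$. Each block raises the height by at least $2$, so $h(X_n)\ge2k(n)\to\infty$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
The greatest distance that a block reaches from its starting point has finite mean, by Theorem~\ref{t:moments}. So this distance is almost surely $o(k)$ for the $k$-th block. By the law of large numbers and the subadditive ergodic theorem, $h(X_{\tau_k})/k$ and $|X_{\tau_k}|/k$ converge almost surely to finite constants, the first at least $2$ and the second at least the first. Finally, $k(n)/n\to1/\hat\ES[\tau_1]$.

Thus $v$ and $\bar v$ exist. Both are positive if $\hat\ES[\tau_1]<\infty$, and both vanish otherwise. If $\gamma>1$, the mean is finite by Theorem~\ref{t:moments}. If $\gamma<1$, apply Proposition~\ref{p:slow} along a sequence of $L$ with $-L^{-1}\log q_L\to\zeta$. It shows that $v=0$, and hence that $\bar v=0$.
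\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exp}]
Let $0<\beta<\gamma\le1$. Since $\hat\ES[\tau_1^\beta]<\infty$, the Marcinkiewicz--Zygmund law gives $\tau_k=o(k^{1/\beta})$ almost surely. Hence $h(X_n)\ge n^\beta$ for large $n$, and the lower limit is at least $\gamma$. Proposition~\ref{p:slow}, along the same sequence as before, shows that it is at most $\gamma$.

If $-L^{-1}\log q_L\to\zeta$, we may use all $L$. As $\log m_{L+1}/\log m_L\to1$, the upper limit is then at most $\gamma$ as well.
\end{proof}

\section{Time spent in traps}\label{s:time}

Here we prove Proposition~\ref{p:time}. Start a walker at every vertex and stop it at time $N$. For a finite set $A$, let
\[
r(A)=\epsilon\sum_{y\in\Gamma}P^\omega_y[T_A\le N],\qquad r(x)=r(\{x\}).
\]
By mass transport,
\begin{equation}\label{e:rbar}
\bar r:=E_p[r(o)]=\epsilon\,\ES[\Ran_N]\le1 .
\end{equation}
The next lemma replaces the union bound that is used on $\Z^d$.

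\begin{lemma}\label{l:first}
Let $\sigma\in\{1,2,\dots,\infty\}$ be such that $\{\sigma=i\}$ is determined by the history of the greedy exploration up to the discovery of $x_i$. Then
\[
E_p\Big[\max_{j\le\sigma}r(x_j);\ \sigma<\infty\Big]\le C\,\bar r\,E_p[\sigma;\sigma<\infty],
\]
where $C$ depends only on $|S|$.
\end{lemma}

\begin{proof}
Fix a history $\mathcal H$ for which $\sigma=i$. It specifies the set $A=\{x_0,\dots,x_i\}$, and it depends only on edges touching $A$. Let $\bar A$ consist of $A$ and its neighbors. Before time $T_{\bar A}$, the walk makes transitions only from vertices outside $\bar A$, and no edge at such a vertex touches $A$. So $r(\bar A)$ is independent of $\mathcal H$. Since $r(x_j)\le r(\bar A)\le\sum_{x\in\bar A}r(x)$, we obtain
\[
E_p\Big[\max_{j\le i}r(x_j);\mathcal H\Big]\le|\bar A|\,\bar r\,P_p[\mathcal H]\le Ci\,\bar r\,P_p[\mathcal H].
\]
Now sum over the histories.
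\end{proof}

For $n\ge1$, let $\sigma_n$ be the least $i$ for which
\[
h(x_i)<-n,\qquad\text{or}\qquad i>n^8\text{ and }h(x_i)\le i^{1/4},
\]
with $\sigma_n=\infty$ if there is none. Put $\rho_M=e^\lambda\sum_{i>M}\exp(-2\lambda i^{1/4})$.

\begin{lemma}\label{l:sigma}
We have $P_p[\sigma_n<\infty]\le Cq_n$ and
\begin{equation}\label{e:bad}
E_p[r(o);\sigma_n<\infty]\le Cn^8q_n\,\bar r .
\end{equation}
On $\I\cap\{\sigma_n=\infty\}$, we have $g(o)\le Cn^8e^{2\lambda n}$, and for each integer $M\ge n^8$ there is $j\le M$ with $\Res(x_j)\le\rho_M$.
\end{lemma}

\begin{proof}
By \eqref{e:dip}, $P_p[\sigma_n\le n^8]\le Cq_n$. By \eqref{e:rise} and Proposition~\ref{p:q},
\[
\sum_{i>n^8}i\,P_p[\sigma_n=i]\le Ce^{-cn^2}\le Cq_n .
\]
These bounds give the first claim and, with Lemma~\ref{l:first}, also \eqref{e:bad}.

On $\I$, the exploration tree contains an infinite ray from $o$, along which the indices increase. The edge $e_i$ has resistance at most $e^{\lambda-2\lambda h(x_i)}$. If $\sigma_n=\infty$, the ray therefore has total resistance at most $n^8e^{\lambda+2\lambda n}+\rho_{n^8}$, which bounds $g(o)$. For the last claim, take $x_j$ to be the last vertex of the ray with index at most $M$.
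\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:time}]
Let $\ell(x)$ be the number of visits to $x$ up to time $N$. Since $\beta\le1$, we have $(N+1)^\beta\le\sum_x\ell(x)^\beta$. Given $\omega$ and $T_x\le N$, the mean of $\ell(x)$ is at most $g(x)$. By Jensen's inequality and mass transport,
\begin{align*}
c\,\epsilon^{-\beta}\le\ES\big[(N+1)^\beta;\I\big]&\le\sum_xE_p\big[P^\omega_o[T_x\le N]\,g(x)^\beta;\I_x\big]\\
&=\epsilon^{-1}E_p\big[r(o)g(o)^\beta;\I\big].
\end{align*}
Almost surely, $\sigma_n=\infty$ for some $n$. Splitting according to the least such $n$, we find from Lemma~\ref{l:sigma} that
\[
E_p\big[r(o)g(o)^\beta;\I\big]\le C\bar r\Big(1+\sum_{n\ge2}\big(n^8e^{2\lambda n}\big)^\beta n^8q_{n-1}\Big).
\]
The series converges, because $q_n\le e^{-\zeta n+o(n)}$ and $2\lambda\beta<\zeta$. The proposition follows from \eqref{e:rbar}.
\end{proof}

\section{The range of the walk}\label{s:range}

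In this section we prove Theorem~\ref{t:range}. The occupation density of the walkers on the infinite clusters is
\[
u(x)=\epsilon\,\one_{\I_x}\sum_{y\in\Gamma}\sum_{n\ge0}(1-\epsilon)^nP^\omega_y[X_n=x].
\]
It is stationary, and $E_p[u(o)]=P_p[\I]$ by mass transport. On $\I_x$, the Markov property gives
\begin{gather}
u(x)=\epsilon+(1-\epsilon)\sum_yu(y)p^\omega(y,x),\label{e:resolvent}\\
r(x)\le u(x)\le r(x)g(x).\label{e:sandwich}
\end{gather}
Put $\phi=u/\pi^\omega$ on the infinite clusters and $\phi=0$ elsewhere. The flux from $x$ to a neighbor $y$ is the stationary function
\[
\mathsf j(x,y)=u(x)p^\omega(x,y)=c^\omega(x,y)\phi(x).
\]
We measure the failure of detailed balance by
\[
\mathcal D=\sum_{s\in S}E_p\Big[\big(\sqrt{\mathsf j(o,s)}-\sqrt{\mathsf j(s,o)}\big)^2\Big].
\]

\subsection{Work bounds entropy production}

\begin{lemma}\label{l:entropy}
We have $\mathcal D\le C\epsilon\big(1+\ES[\max_{n\le N}h(X_n)]\big)$.
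\end{lemma}

\begin{proof}
On the infinite clusters, define the stationary function
\[
F(x)=\log\big(e^{2\lambda h(x)}\phi(x)\big).
\]
By \eqref{e:pi}, $|F-\log u|\le C$. By \eqref{e:resolvent}, $u\ge\epsilon$, and $u(y)\ge\kappa u(x)/2$ when $\{x,y\}$ is open. So $F$ is bounded below, and its increments along open edges are bounded. Below, only open edges of infinite clusters contribute to the expectations.

We use the inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ and mass transport to obtain
\begin{align}
2\mathcal D&\le\sum_sE_p\Big[\mathsf j(o,s)\log\frac{\mathsf j(o,s)}{\mathsf j(s,o)}\Big]\nonumber\\
&=2\lambda\sum_sE_p[\mathsf j(o,s)]\,h(s)+\sum_sE_p\big[\mathsf j(o,s)(F(o)-F(s))\big].\label{e:ep}
\end{align}
By mass transport again, the first sum in \eqref{e:ep} equals
\[
\epsilon\sum_{n\ge0}(1-\epsilon)^n\,\ES\big[h(X_{n+1})-h(X_n);\I\big]=\frac\epsilon{1-\epsilon}\ES[h(X_N);\I].
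\]
This is at most $2\epsilon\,\ES[\max_{n\le N}h(X_n)]$.

To treat the second sum, put $F_M=\min(F,M)$ for $M\ge0$. This function is bounded, so mass transport and \eqref{e:resolvent} give
\begin{align*}
\sum_sE_p\big[\mathsf j(o,s)(F_M(o)-F_M(s))\big]&=E_p\Big[F_M(o)\Big(u(o)-\frac{u(o)-\epsilon}{1-\epsilon}\Big);\I\Big]\\
&=\frac\epsilon{1-\epsilon}E_p\big[F_M(o)(1-u(o));\I\big].
\end{align*}
We have $F_M\le C$ where $u\le1$, and $F_M\ge-C$ where $u\ge1$. Hence $F_M\,(1-u)\le C(1+u)$, and the last display is at most $C\epsilon$. Let $M\to\infty$ and use dominated convergence.
\end{proof}

\subsection{Entropy production bounds the range}

\begin{proof}[Proof of Theorem~\ref{t:range}]
We fix integers $n\ge1$ and $M\ge n^8$, and split $\bar r=E_p[r(o)]$ over three events.

On $\I^c$ we have $r(o)\le\epsilon|K(o)|$. By Proposition~\ref{p:greedy}, this event contributes at most $C\epsilon$. By \eqref{e:bad}, the event $\{\sigma_n<\infty\}$ contributes at most $Cn^8q_n\bar r$.

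On $\I\cap\{\sigma_n=\infty\}$, take $j\le M$ as in Lemma~\ref{l:sigma}. By \eqref{e:sandwich},
\[
\phi(x_j)\le r(x_j)\Res(x_j)\le\rho_M\,r(x_j).
\]
An open path of length at most $M$ joins $o$ to $x_j$, and its edges have conductance at least $e^{-2\lambda M}$. We sum the increments of $\sqrt\phi$ along this path and use the Cauchy--Schwarz inequality. Since $r(o)\le u(o)\le C\phi(o)$, this gives
\[
r(o)\le C\rho_M\max_{j\le M}r(x_j)+CMe^{2\lambda M}\sum_{|x|\le M}\sum_{s\in S}\Big(\sqrt{\mathsf j(x,xs)}-\sqrt{\mathsf j(xs,x)}\Big)^2 .
\]
Apply Lemma~\ref{l:first} to the first term, with $\sigma=M$ if $x_M$ exists and $\sigma=\infty$ otherwise. By stationarity, the second term has mean $C_M\mathcal D$ for a constant $C_M$.

Altogether,
\[
\bar r\le C\epsilon+C\big(n^8q_n+M\rho_M\big)\bar r+C_M\mathcal D,
\]
where $C$ does not depend on $n$, $M$ or $\epsilon$. Choose $n$, and then $M$, so that the coefficient of $\bar r$ on the right is at most $1/2$. As $\bar r$ is finite, we conclude that $\bar r\le C(\epsilon+\mathcal D)$. The theorem follows from \eqref{e:rbar} and Lemma~\ref{l:entropy}.
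\end{proof}

\section{The percolation input}\label{s:perco}

We use two results from the literature. For a finite set $W$, let $\Phi(W)$ be the least number of edges of $G$ whose removal separates $W$ from infinity.

\begin{theorem}[{\cite[Theorems 1 and 2]{DERST}}]\label{t:DERST}
Let $p>p_c$. There are $c,C>0$ such that, for all $n\ge1$ and all finite $W\subset\Gamma$,
\begin{align}
P_p\big[|K(o)|<\infty,\ |x|\ge n\text{ for some }x\in K(o)\big]&\le Ce^{-cn},\label{e:radius}\\
P_p[W\text{ is not joined to infinity}]&\le e^{-c\Phi(W)}.\label{e:set}
\end{align}
\end{theorem}

\begin{theorem}[{\cite[Section 3]{BLS}}]\label{t:BLS}
\begin{enumerate}
\item[(i)] Let $G$ be nonamenable, $p>p_c$ and $\omega\sim P_p$. There is a random forest $\mathfrak F_0\subset\omega$, jointly invariant with $\omega$, such that $P[o\in\mathfrak F_0]>0$ and $E[\deg_{\mathfrak F_0}o\mid o\in\mathfrak F_0]>2$.
\item[(ii)] Let $\mathfrak F_1$ be an invariant random forest with $E[\deg_{\mathfrak F_1}o\mid o\in\mathfrak F_1]>2$. There are $\iota>0$ and a random subforest $\mathfrak F$, jointly invariant with $\mathfrak F_1$, such that $P[o\in\mathfrak F]>0$ and every finite set $W$ of vertices of $\mathfrak F$ has at least $\iota|W|$ boundary edges in $\mathfrak F$.
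\end{enumerate}
\end{theorem}

Fix $p'\in(p_c,p)$. We realize $\omega$ as $\max(\omega',\eta)$, where $\omega'\sim P_{p'}$ and $\eta\sim P_{p''}$ are independent and $p''=(p-p')/(1-p')$. We prove that $\nu>0$ separately for amenable and nonamenable graphs; the rest of the argument is common to both cases.

\subsection{The amenable case}

Fix $\psi$ and $M>\|\psi\|_\infty$. For a finite set $B$ and $a\in\R$, put
\[
W_a=B\cap\{a<h\le a+1\},\qquad W_a'=B\cap\{a-M<h+\psi\le a+1+M\}.
\]
Then $W_a$ is deterministic and $W_a\subset W'_a$. The rays $\{xt^j:j\ge0\}$ with $x\in W_a$ are disjoint, so $\Phi(W_a)\ge|W_a|$.

Let $n_a$ be the number of $\omega$-open edges leaving $W'_a$. Given $\omega$, all of them are $\omega'$-closed with probability $(1-p'/p)^{n_a}$, and in that case $W_a$ is not joined to infinity in $\omega'$. By Jensen's inequality and \eqref{e:set} at $p'$,
\[
(1-p'/p)^{E_p[n_a]}\le e^{-c|W_a|}.
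\]
Thus $E_p[n_a]\ge c|W_a|$, where $c$ does not depend on $\psi$, $B$ or $a$.

We integrate over $a$. An edge $\{x,y\}$ inside $B$ leaves $W'_a$ for a set of $a$ of measure at most $2|(h+\psi)(y)-(h+\psi)(x)|$. An edge of the edge boundary $\partial B$ does so for a set of measure at most $2M+1$. Therefore
\[
c|B|\le2|B|\Cost(\psi)+(2M+1)|\partial B| .
\]
By amenability, $|\partial B|/|B|$ may be made arbitrarily small. Hence $\nu\ge c/2$. \qed

\subsection{The nonamenable case}

We find nonamenable forests inside thick slabs, and show that on such a forest $\psi$ is nearly determined by the configuration in the slab. This is a variant of the spectral gap for Bernoulli shifts of nonamenable groups; see \cite{LN} for another use of that idea.

\step{Step 1: Independent forests in slabs.}
Take $\mathfrak F_0\subset\omega'$ as in Theorem~\ref{t:BLS}(i). Let $L$ be an integer, and let $U$ be independent and uniform on $\R/L\Z$. The \emph{slabs} $\{jL\le h+U<(j+1)L\}$, $j\in\Z$, form a random partition of $\Gamma$. It is invariant when $x\in\Gamma$ acts on $U$ by subtracting $h(x)$.

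Each edge joins different slabs with probability at most $1/L$. We fix $L$ so large that, after such edges are deleted from $\mathfrak F_0$, the conditional mean degree still exceeds $2$. Let $\mathfrak F$ be the subforest given by Theorem~\ref{t:BLS}(ii). We sample it conditionally on the sliced forest, independently of all else, so that $(U,\omega',\mathfrak F)$ is invariant.

Given $U$, we now resample the restrictions of $(\omega',\mathfrak F)$ to the slabs independently, each from its own conditional law. We also resample $\omega'$ independently on the edges between slabs. This preserves invariance, the stated properties of $\mathfrak F$, and the fact that $\omega'\sim P_{p'}$ is independent of $U$. As before, $\eta$ is independent of everything else.

Let $\G_x$ be generated by $U$ and the restriction of $(\omega',\mathfrak F)$ to the slab of $x$. Fix $\psi$, and put $\bar\psi(x)=E[\psi(x)\mid\G_x]$.

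\step{Step 2: On the forest, $\psi$ is close to $\bar\psi$.}
We claim that, with $C$ independent of $\psi$,
\begin{equation}\label{e:close}
E\big[|\psi(o)-\bar\psi(o)|;\ o\in\mathfrak F\big]\le C\Cost(\psi).
\end{equation}
Put $f_a(x)=\one\{h(x)+\psi(x)>a\}$. The mean absolute deviation of an indicator is twice its variance, so
\begin{equation}\label{e:mad}
E\big[|\psi(o)-\bar\psi(o)|\ \big|\ \G_o\big]\le2\int_\R\Var(f_a(o)\mid\G_o)\,da .
\end{equation}

Call a variable \emph{outer for $x$} if it is one of the $\eta(e)$, or one of the $\omega'(e)$ with $e$ not inside the slab of $x$. Given $\G_x$, the outer variables are independent Bernoulli variables, and they determine $\omega$. Let $B$ range over the finite non-empty sets of variables $\eta(e),\omega'(e)$. Let $\chi_B$ be the product of the members of $B$, each centered and scaled to have variance one.

Define $\hat f_B(x)\in L^2(\R,da)$ to be the function $a\mapsto E[f_a(x)\chi_B\mid\G_x]$ if all members of $B$ are outer for $x$, and to be zero otherwise. Parseval's identity gives
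\begin{equation}\label{e:pars1}
\sum_B\|\hat f_B(x)\|^2=\int_\R\Var(f_a(x)\mid\G_x)\,da\le2\|\psi\|_\infty .
\end{equation}
For $x$ and $y$ in the same slab, it gives
\begin{equation}\label{e:pars2}
\sum_B\|\hat f_B(x)-\hat f_B(y)\|^2\le E\big[|(h+\psi)(x)-(h+\psi)(y)|\ \big|\ \G_x\big].
\end{equation}

A simultaneous translation of $x$, $y$, $B$ and the randomness only shifts the variable $a$, so it leaves these norms unchanged. Let $V(B)$ be the set of endpoints of the edges that index $B$. For any $H(x,B)\ge0$ that is invariant in this sense, mass transport gives
\begin{equation}\label{e:mtB}
E\sum_BH(o,B)=E\sum_{B:\,o\in V(B)}\frac1{|V(B)|}\sum_xH(x,B).
\end{equation}
By \eqref{e:pars1} and \eqref{e:mtB}, the function $x\mapsto\|\hat f_B(x)\|$ is almost surely square summable for every $B$. Cheeger's inequality on $\mathfrak F$ \cite[Section 6.2]{LP} therefore applies to it, and yields
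\[
\sum_{x\in\mathfrak F}\|\hat f_B(x)\|^2\le C\sum_{x}\sum_{s:\,\{x,xs\}\in\mathfrak F}\|\hat f_B(x)-\hat f_B(xs)\|^2 .
\]
Apply \eqref{e:mtB} to both sides. Every edge of $\mathfrak F$ is open and lies inside a slab, so \eqref{e:pars1} and \eqref{e:pars2} give
\[
E\Big[\int_\R\Var(f_a(o)\mid\G_o)\,da;\ o\in\mathfrak F\Big]\le C\Cost(\psi).
\]
With \eqref{e:mad}, this proves \eqref{e:close}.

\step{Step 3: Joining consecutive slabs.}
Let $y=t^L$, which lies in the slab above that of $o$. Let $A$ be the event that the path $o,t,\dots,t^L$ is $\eta$-open, and put $A'=A\cap\{o\in\mathfrak F,\ y\in\mathfrak F\}$.

Given $U$, the event $A$ and the $\sigma$-fields $\G_o$ and $\G_y$ are independent. Translation by $y$ fixes $U$, so $(\one\{o\in\mathfrak F\},\bar\psi(o))$ and $(\one\{y\in\mathfrak F\},\bar\psi(y))$ have the same conditional law. It follows that
\[
E[\bar\psi(y)-\bar\psi(o);A']=0,\qquad P[A']=P[A]\,E\big[P[o\in\mathfrak F\mid U]^2\big]>0 .
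\]
Using \eqref{e:close} at both $o$ and $y$, we obtain
\begin{align*}
L\,P[A']&=E\big[h(y)+\bar\psi(y)-\bar\psi(o);A'\big]\\
&\le E\big[|h(y)+\psi(y)-\psi(o)|;A\big]+C\Cost(\psi)\le(L+C)\Cost(\psi).
\end{align*}
The last inequality is the triangle inequality along the open path. The left-hand side is positive and does not depend on $\psi$. Hence $\nu>0$. \qed

\subsection{Many paths in a half-space}

Say that a path \emph{rises from $W$ above $a$} if it is open, infinite and self-avoiding, starts in $W$, and thereafter stays in $\{h>a\}$. The case $W=\{o\}$, $a=0$ of the next lemma completes the proof of Theorem~\ref{t:flux}.

\begin{lemma}\label{l:paths}
For each $p\in(p_c,1)$ there are $\delta,c>0$ such that the following holds for all $a\in\R$ and all finite $W\subset\{a-\delta<h\le a\}$. With probability at least $c$, any set of edges that meets every path rising from $W$ above $a$ has at least $c|W|$ elements.
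\end{lemma}

\begin{proof}
\step{Step 1: A stationary flow.}
Consider the $L^1$ space of the pairs $(s,\omega)$ for which $\{o,s\}$ is open. In this space, $\nu$ is the distance from the function $h(s)$ to the subspace of functions $\psi(s)-\psi(o)$. By the Hahn--Banach theorem, there is a stationary function $f(x,y)\in[-1,1]$, supported on open edges, such that
\[
\sum_sE_p[f(o,s)]h(s)=\nu,\qquad\sum_sE_p\big[f(o,s)(\psi(s)-\psi(o))\big]=0\quad\text{for all }\psi .
\]
Put $m(x,y)=\frac12(f(x,y)-f(y,x))^+$, so that $m(x,y)+m(y,x)\le1$. By mass transport, the two identities become
\[
\sum_sE_p[m(o,s)]h(s)=\frac\nu2,\qquad\sum_ym(x,y)=\sum_ym(y,x)=:m(x)\quad\text{a.s.}
\]

Let $(Y_n)$ be the Markov chain with transition probabilities $m(x,y)/m(x)$. Start it at $o$, with the environment weighted by $m(o)$. By mass transport and the last identity, the environment seen from $Y_n$ is a stationary sequence. The increments of $h(Y_n)$ are therefore stationary, with positive mean.

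By the ergodic theorem, $h(Y_n)\to\infty$ with positive probability. On this event, consider the last time at which $h(Y_n)$ attains its minimum. Stationarity shows that, for some $\delta>0$, the event
\[
\mathcal U=\big\{h(Y_n)\to\infty,\text{ and }h(Y_n)\ge h(Y_0)+\delta\text{ for all }n\ge1\big\}
\]
has positive probability.

\step{Step 2: Counting edges.}
Give each trajectory of $Y$ started at $x\in W$ its probability multiplied by $m(x)$. Let $Z$ be the total weight of the trajectories in $\mathcal U$. Then $E_p[Z]=c|W|$ and $Z\le|S||W|$, so $Z\ge c|W|/2$ with probability bounded below.

A trajectory in $\mathcal U$ never returns to $W$, and its loop-erasure rises from $W$ above $a$. The trajectories that step from $y$ to $z$ without having returned to $W$ have total weight at most $m(y,z)$. Indeed, reversing time bounds this weight by $m(y,z)$ times the probability that the reversed chain, started at $y$, hits $W$. So each edge is used by trajectories in $\mathcal U$ of total weight at most $1$. Any set of edges as in the statement thus has at least $Z$ elements.
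\end{proof}

\subsection{The greedy exploration is thin}

The next proof adapts a standard sprinkling argument, which shows that large clusters cannot touch in many places without merging. See \cite{HPS,Hu} and \cite[Section 2]{DERST}.

\begin{lemma}\label{l:thin}
For all $a\in\R$ and $w\ge1$,
\[
P_p\big[\,|\{i:a\le h(x_i)\le a+1\}|>w\,\big]\le Ce^{-cw}.
\]
\end{lemma}

\begin{proof}
We use Lemma~\ref{l:paths} at $p'$. It suffices to bound the probability of the event $\mathcal A$ that the exploration finds more than $w$ vertices in the band $\{a-\delta<h\le a\}$, where $w\ge1$ is an integer.

On $\mathcal A$, stop the exploration when the $(w+1)$-st such vertex is found. Let $A$ be the set of vertices found before it, and let $W$ consist of the $w$ vertices of $A$ in the band. All examined edges touch $A$. By the greedy rule, every edge from $A$ to $\{h>a\}\setminus A$ has been examined and is closed.

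Let $I$ be the union of the infinite $\omega'$-clusters of $\{h>a\}$. On $\mathcal A$, it follows that $A\cap I=\emptyset$. Let $Q$ be the number of edges from $A$ to $I$. These are exactly the examined edges that touch $I$, and all of them are closed. Given $\omega'$, each newly examined edge is open with conditional probability at least $p''$. So the first $k$ examined edges that touch $I$ are all closed with probability at most $(1-p'')^k$, and
\begin{equation}\label{e:touch}
P[\mathcal A,\ Q\ge k]\le(1-p'')^k .
\end{equation}

Conversely, condition on a history in $\mathcal A$. On the edges that do not touch $A$, the configuration $\omega'$ is still Bernoulli with parameter $p'$. Complete it to $\tilde\omega\sim P_{p'}$ by resampling the edges that touch $A$. If an $\tilde\omega$-open path rises from $W$ above $a$, then the edge by which it last leaves $A$ leads into $I$. By Lemma~\ref{l:paths}, $Q\ge cw$ with conditional probability at least $c$. With \eqref{e:touch}, this gives $cP_p[\mathcal A]\le(1-p'')^{cw}$.
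\end{proof}

\begin{proof}[Proofs of Propositions~\ref{p:q} and~\ref{p:greedy}]
Let $q_n'$ be the probability that the exploration goes below $-n$. Recall that this happens exactly when $K_n(o)$ is finite and is left by an open edge.

\step{Step 1: Comparing $q_n'$ and $q_n$.}
Clearly $q_n\le q'_n$. When the first vertex $x_i$ below $-n$ is found, no edge inside $\{h\le h(x_i)\}$ has been examined. By Theorem~\ref{t:flux} for $-h$, the vertex $x_i$ is joined to infinity in this half-space with conditional probability at least $c$. Hence $q_n\ge cq_n'$, which is \eqref{e:dip}.

\step{Step 2: The lower bound on $q_n$.}
Open the path $o,t^{-1},\dots,t^{-n-1}$, and close all other edges that touch its first $n+1$ vertices. This shows that $q'_n\ge(p(1-p)^{|S|})^{n+1}$.

\step{Step 3: The upper bound on $q_n$.}
Fix $\alpha>0$. If the exploration goes below $-n$, then $K_n(o)$ is finite and has at least one vertex of height less than $1-n$. By Lemma~\ref{l:thin}, the probability that it is finite with more than $\alpha n$ such vertices is at most $Ce^{-c\alpha n}$.

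The event that $K_n(o)$ is finite, with between $1$ and $\alpha n$ such vertices, depends only on edges inside $\{h\ge-n\}$. Given these edges, with probability at least $(1-p)^{|S|\alpha n}$ all edges from $K_n(o)$ to $\{h<-n\}$ are closed. In that case $K(o)$ is finite and reaches distance $n-1$. By \eqref{e:radius}, the event has probability at most $(1-p)^{-|S|\alpha n}Ce^{-cn}$. Taking $\alpha$ small, we obtain $q_n'\le Ce^{-cn}$. This proves Proposition~\ref{p:q}.

\step{Step 4: Proof of \eqref{e:rise}.}
Let $i$ be large, and put $w=i^{1/4}$ and $A=\{x_0,\dots,x_{i-1}\}$. By Lemma~\ref{l:thin} and Step 3, outside an event of probability $Cie^{-cw}$,
\begin{equation}\label{e:shape}
A\subset\{h\ge-w\},\qquad|A\cap\{k\le h\le k+1\}|\le w\quad\text{for all }k\in\Z .
\end{equation}
Consider the first moment, if any, at which exactly $i$ vertices have been found and no unexamined edge leads from $A$ to $\{h>w\}\setminus A$. If $h(x_i)\le w$, there is such a moment. Let $\mathcal B$ be the event that it exists and that \eqref{e:shape} holds.

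On $\mathcal B$, the set $A$ has a vertex of height at least $i^{3/4}/2$. The unexamined edges leaving $A$ start at heights in $[-w,w+1]$, so there are at most $Cw^2$ of them. With conditional probability at least $(1-p)^{Cw^2}$ they are all closed, and then $K(o)=A$. By \eqref{e:radius},
\[
P_p[\mathcal B]\le(1-p)^{-Ci^{1/2}}\,C\exp(-c\,i^{3/4}).
\]
This proves \eqref{e:rise}.

\step{Step 5: Finite clusters.}
If $i<|K(o)|<\infty$, then either $h(x_i)\le i^{1/4}$, or $K(o)$ is finite and reaches distance $i^{1/4}$. By \eqref{e:rise} and \eqref{e:radius}, the probabilities of these events are summable in $i$. Hence $E_p[|K(o)|;\I^c]<\infty$.
\end{proof}

\end{document}
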